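# Finite-dimensional irreducible representations of the higher-rank q-Onsager algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the finite-dimensional irreducible representations of the generalized $q$-Onsager algebras (split affine $\imath$quantum groups) of all types ADE and all ranks at least two, for transcendental $q$. They are parametrized by a tuple of rational functions, which replaces the Drinfeld polynomials, together with a simple module over an explicit algebra of commuting and anticommuting involutions. Each occurs in a tensor product of Kirillov–Reshetikhin modules with one of finitely many explicit seed modules.

## 1. Introduction and main theorem

Let $\mathfrak g$ be a simple Lie algebra of type ADE and rank at least 2, with node set $I$ and affine Cartan matrix $(c_{ij})_{i,j\in I\cup\{0\}}$. Write $i\sim j$ if $c_{ij}=-1$. Let $q\in\mathbb C$ be transcendental and put $[m]=(q^m-q^{-m})/(q-q^{-1})$. The *generalized $q$-Onsager algebra* $\mathcal O$ [BB, K] has generators $B_i$, $i\in I\cup\{0\}$, and relations
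$$B_iB_j=B_jB_i\quad(c_{ij}=0),\qquad B_i^2B_j-[2]B_iB_jB_i+B_jB_i^2=-q^{-1}B_j\quad(i\sim j).$$
All $\mathcal O$-modules in this paper are finite-dimensional.

### Previous results

Ito and Terwilliger [IT1] used Drinfeld polynomials to classify irreducible non-nilpotent pairs satisfying the cubic $q$-Serre relations. They then treated the $q$-Onsager algebra, the rank-one analogue of $\mathcal O$, for modules with diagonalizable generators [IT2]. With Nomura they classified tridiagonal pairs over algebraically closed fields [INT].

In higher rank, classifications are known for the symplectic twisted $q$-Yangians [GM] and for several families of twisted Yangians [M, GRW]. For $\mathcal O$ itself, Lu–Wang [LW] and Zhang [Z] found a current presentation. Przeździecki [P] and Li–Przeździecki [LP] computed, in classical types, the spectra of its commuting currents on modules restricted from the quantum loop algebra. See [BG] for recent work in rank one.

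To my knowledge, the simple $\mathcal O$-modules had not been classified in any rank above one. The obstacles identified in [P] are the lack of a triangular decomposition and of a suitable order on the spectra. We give a complete classification.

### The parameters

A *letter* is a pair $(i,a)\in I\times\mathbb C^\times$. Draw arrows
$$(i,a)\to(i,q^{-2}a),\qquad (i,a)\to(j,qa)\quad(j\sim i).$$
Call $(i,a)$ *resonant* if $a\in\pm q^{\mathbb Z}$. The inversion $(i,a)\mapsto(i,a^{-1})$ permutes the connected components of this graph and fixes exactly the resonant ones. Choose one component from each inverse pair of nonresonant components, and let $\Sigma$ be their union. Define $\deg(i,\pm q^r)=r$. Letters in $\Sigma$ have degree $1$, and their inverses have degree $-1$.

A *type* is one of the following six families $(Z_i)_{i\in I}$:

- all $Z_i$ equal the same set, which is one of $\{1,-1\}$, $\{q,-1\}$, $\{1,-q\}$, $\{q,-q\}$;
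- the $Z_i$ alternate between $\{1,q\}$ and $\{-1,-q\}$ along the Dynkin diagram, in one of the two possible ways.

Put
$$Y_a(z)=\frac{(1-q^2z/a)(1-q^{-2}az)}{(1-z/a)(1-az)}.$$
A tuple $\theta=(\theta_i(z))_{i\in I}$ is *dominant* if, for some type, it is a finite product
$$\theta_i(z)=\frac{\prod_{c\in Z_i}(1-cz)(1-z/c)}{(1-z^2)^2}\prod_{a:\,(i,a)\in\Sigma}Y_a(z)^{m_{i,a}}\prod_{\varepsilon=\pm1,\ k\ge1}Y_{\varepsilon q^{k+1}}(z)^{m_{i,\varepsilon,k}},$$
with $m_{i,a}\in\mathbb Z_{\ge0}$ and $m_{i,\varepsilon,k}\in\mathbb Z$. The type and the exponents are determined by $\theta$.

For $p=(i,\varepsilon,k)\in I\times\{\pm1\}\times\mathbb Z_{\ge1}$ set
$$\vartheta_i=(1-z^2)^2\theta_i,\qquad n_p=-\tfrac12\sum_{s=0}^{k-1}\operatorname{ord}_{z=\varepsilon q^{k-1-2s}}\vartheta_i,\qquad D(\theta)=\{p:n_p\ge0\}.$$
For dominant $\theta$ we have $n_p=-m_p-1$ if $Z_i$ meets $\varepsilon q^{k+1+2\mathbb Z}$, and $n_p=-m_p$ otherwise.

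Let $C(\theta)$ be the algebra with generators $c_p$, $p\in D(\theta)$, and the following relations:

- $c_p^2=1$;
- $c_{i,\varepsilon,k}$ and $c_{j,\varepsilon,l}$ anticommute if $i\sim j$ and $\min(k,l)$ is odd;
- all other pairs commute.

A $C(\theta)$-module is *stable* if $c_{i,\varepsilon,k+2}=c_{i,\varepsilon,k}$ on it for all but finitely many $(i,\varepsilon,k)\in D(\theta)$.

> **Theorem.** The isomorphism classes of finite-dimensional simple $\mathcal O$-modules are in bijection with the pairs $(\theta,V)$, where $\theta$ is dominant and $V$ is an isomorphism class of stable simple $C(\theta)$-modules.
>
> If $M$ corresponds to $(\theta,V)$, then $\theta$ is the top $\ell$-weight of $M$ (§2.2), and
> $$\dim M_\theta=2^{\sum_{p\in D(\theta)}n_p}\dim V.$$

> **Corollary.** Every simple $\mathcal O$-module is a composition factor of $S\otimes W_1\otimes\dots\otimes W_r$, where the $W_s$ are Kirillov–Reshetikhin modules and $S$ is one of the finitely many seeds of §7. It occurs in the restriction of a finite-dimensional type 1 module of the quantum loop algebra if and only if all $Z_i=\{1,-1\}$.

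The parameter $V$ amounts to a list of signs. Let $C_N$ be the subalgebra generated by the $c_{i,\varepsilon,k}$ with $k\le N$. The element $c_{i,\varepsilon,k}c_{i,\varepsilon,k+2}$ commutes with every generator except the $c_{j,\varepsilon,k+1}$ with $j\sim i$. For large $k$, the list of types shows that these generators are absent. So for large $N$, $C(\theta)$ is the tensor product of $C_N$ with the algebra generated by these central involutions, $k\ge N-1$.

The algebra $C_N$ is a twisted group algebra of an elementary abelian 2-group. If its commutation form has rank $2r$ and nullity $d$, it has $2^d$ simple modules, each of dimension $2^r$. Sign changes of the generators permute them transitively.

**Plan.** Section 3 shows that the algebra acting on the top $\ell$-weight space is generated by the commuting currents and certain strings of current operators. Sections 4 and 5 replace these strings by operators satisfying Clifford relations. Section 6 derives dominance, and Section 7 constructs all the modules.

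## 2. Currents and the coaction

### 2.1. The current presentation

We use [LW] and [Z, Theorem 3.2], with all central parameters equal to 1. The algebra $\mathcal O$ is generated by the coefficients of
$$B_i(z)=\sum_{m\in\mathbb Z}B_{i,m}z^m,\qquad \Theta_i(z)=\exp\Big((q-q^{-1})\sum_{m>0}H_{i,m}z^m\Big)\qquad(i\in I).$$
Our $\Theta$ is the series $\acute\Theta$ of [LW]. Put $\delta(z)=\sum_{m\in\mathbb Z} z^m$ and $\Phi_i(z)=\frac{z^{-1}-z}{q-q^{-1}}\Theta_i(z)$. The defining relations say that the $H_{i,m}$ commute, that $B_i(z)$ and $B_j(w)$ commute if $c_{ij}=0$, and that
$$[H_{i,m},B_j(w)]=\tfrac{[mc_{ij}]}{m}(w^{-m}-w^m)B_j(w),\tag{1}$$
$$(q^{c_{ij}}w-u)B_j(w)B_i(u)+(q^{c_{ij}}u-w)B_i(u)B_j(w)=\delta_{ij}\,\delta(uw)\big(\Phi_i(u)+\Phi_i(w)\big),\tag{2}$$
$$B_{i,k}^2B_{j,l}-[2]B_{i,k}B_{j,l}B_{i,k}+B_{j,l}B_{i,k}^2=-q^{-1}B_{j,l}\qquad(i\sim j).\tag{3}$$
Let $\mathfrak h$ be the span of the $H_{i,m}$, and $\mathcal H$ the algebra they generate. By [LW], for $i\sim j$ every coefficient of
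$$\operatorname{Sym}_{u_1,u_2}\big(B_i(u_1)B_i(u_2)B_j(w)-[2]B_i(u_1)B_j(w)B_i(u_2)+B_j(w)B_i(u_1)B_i(u_2)\big)\tag{4}$$
lies in $\sum_m\mathcal HB_{j,m}\mathcal H$.

The currents with a fixed index $i$ generate a copy $\mathcal O_i$ of the $q$-Onsager algebra, presented by the relations involving only $i$. In it, $H_{i,1}=q^2B_{i,-1}B_{i,0}-B_{i,0}B_{i,-1}$. Put $\kappa=q(q-q^{-1})^2$. For any scalars $b_\pm$, substitution in (1) and (2) shows that
$$B_i(z)=b_+\delta(z)+b_-\delta(-z),\qquad\Theta_i(z)=1+\kappa\sum_{\varepsilon=\pm1}b_\varepsilon^2\frac{\varepsilon z}{(1-\varepsilon z)^2}\tag{5}$$
defines a character of $\mathcal O_i$.

Let $\zeta_{ij}(u,w)=\dfrac{w-q^{c_{ij}}u}{q^{c_{ij}}w-u}$. Relation (1) is equivalent to
$$\Theta_i(z)B_j(w)=\zeta_{ij}(z,w)^{-1}\zeta_{ij}(z^{-1},w)^{-1}B_j(w)\Theta_i(z).\tag{6}$$
Let $A_{(j,w)}$ be the tuple, indexed by $i$, of the scalar factors in (6). The matrices $([mc_{ij}])_{i,j\in I}$ are invertible. So by (1), the only multiplicative relations among these tuples are $A_{(j,w)}A_{(j,1/w)}=1$ and $A_{(j,\pm1)}=1$. Hence $\deg$ defines a homomorphism on the group they generate.

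### 2.2. Words

Let $M$ be an $\mathcal O$-module. Define $B_i[f]$ for Laurent polynomials $f$ by $B_i[z^m]=B_{i,-m}$. Then
$$[H_{i,1},B_i[f]]=B_i[\eta f],\qquad \eta(z)=[2](z^{-1}-z).$$
Since $\operatorname{ad}H_{i,1}$ satisfies a polynomial equation on $\operatorname{End}M$, the map $f\mapsto B_i[f]$ kills a nonzero ideal. It is therefore a finite sum $\sum_aB_{(i,a)}[f]$, where $B_{(i,a)}[f]$ depends only on a finite jet of $f$ at $a$.

For a word $\mathsf a_1\cdots\mathsf a_r$ in the letters, put
$$B_{\mathsf a_1\cdots\mathsf a_r}[f_1(z_1)\cdots f_r(z_r)]=B_{\mathsf a_r}[f_r]\cdots B_{\mathsf a_1}[f_1].$$
Thus **the leftmost letter acts first**. This extends linearly to all formal germs $f(z_1,\dots,z_r)$, which we call *coefficients*. We also call the resulting operators words. The degree of a word is the sum of the degrees of its letters.

The left side of (2) is killed on $M$ by a nonzero polynomial in $u$. Hence $\Phi_i$ is rational on $M$ and $\Phi_i(1/z)=-\Phi_i(z)$. Equivalently, $\Theta_i(1/z)=\Theta_i(z)$. For letters $\mathsf a=(i,a)$ and $\mathsf b=(j,b)$, with variables $u$ and $w$, relation (2) becomes
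$$B_{\mathsf{ab}}[(q^{c_{ij}}w-u)f]+B_{\mathsf{ba}}[(q^{c_{ij}}u-w)f]=-\delta_{ij}\delta_{ab,1}\operatorname*{Res}_{u=a}f(u,u^{-1})\Phi_i(u)\frac{du}u.\tag{7}$$
"Modulo shorter words" will mean modulo $\mathcal H$-linear combinations of shorter words. Relation (7) gives the following rule.

**Exchange rule.** Modulo shorter words, a subword $\mathsf{ab}$ can be replaced by $\mathsf{ba}$, with a new coefficient, unless $\mathsf a\to\mathsf b$ is an arrow. If it is an arrow, the replacement is still possible when the coefficient is divisible by $q^{c_{ij}}w-u$.

Let $M_\theta$ be the joint generalized eigenspace of the $\Theta_i(z)$ with eigenvalues $\theta_i(z)$. If $M_\theta\neq0$, then $\theta$ is an *$\ell$-weight*. By (6), a letter $\mathsf a$ maps $M_\theta$ into $M_{\theta A_{\mathsf a}}$. An $\ell$-weight $\theta$ is *top* if $\theta A_{\mathsf a_1}\cdots A_{\mathsf a_r}$ is not an $\ell$-weight whenever $\sum\deg\mathsf a_s<0$. Every nonzero module has a top $\ell$-weight.

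### 2.3. The coaction

Let $U=U_q(L\mathfrak g)$, with Chevalley generators $E_i,F_i,K_i$ and Drinfeld generators $x^\pm_{i,m}$, $\phi_i^\pm(z)$. Let $U_i\cong U_q(L\mathfrak{sl}_2)$ be the subalgebra attached to $i\in I$ [Be]. Put $G_i=-K_i^{-1}E_i$. The coaction [K]
$$\rho:\mathcal O\to\mathcal O\otimes U,\qquad \rho(B_i)=B_i\otimes K_i^{-1}+1\otimes(F_i+G_i),$$
makes $M\otimes W$ an $\mathcal O$-module for each finite-dimensional $U$-module $W$. Let $\rho_i:\mathcal O_i\to\mathcal O_i\otimes U_i$ be the rank-one coaction. Grade $\mathcal O\otimes U$ by the weight of the second factor in the root lattice of $\mathfrak g$, whose positive cone is $Q^+$.

**Proposition 1.**

(a) For $B\in\mathcal O_i$, all weights of $\rho(B)-\rho_i(B)$ lie in $(\mathbb Z\alpha_i+Q^+)\setminus\mathbb Z\alpha_i$.

(b) We have $\rho(\Theta_i(z))=\Theta_i(z)\otimes\phi_i^+(z)\phi_i^-(z^{-1})$ plus terms of weights in $Q^+\setminus\{0\}$.

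We quote (b) for $\rho_i$ from [P, Theorems 1.1 and 1.2]. The classical types are treated in [P, LP]. The following reduction to rank one is uniform. It is modelled on the quasi-$K$-matrix intertwiners of [WZ].

*Proof.* The braid automorphism $\mathsf T_i$ of $\mathcal O$ sends $B_j$ to $B_jB_i-qB_iB_j$ for $j\sim i$ and fixes the other generators [LW]. Lusztig's automorphism $T_i$ of $U$ acts on $F_j$ and on $G_j$ by the same formula for $j\sim i$. It also satisfies $T_iF_i=G_i$ and $T_iG_i=K_iF_iK_i$.

Put $\tau_i=\mathsf T_i\otimes T_i$, $b=B_i\otimes1$, $t=1\otimes K_iF_i$ and $P(t)=1+\kappa(bt+t^2)$. Define a power series $\Omega$ by $\Omega(0)=1$ and $\Omega(q^{-2}t)=P(t)\Omega(t)$. We claim that
$$\rho(\mathsf T_iB_j)\,\Omega=\Omega\,\tau_i\rho(B_j)\quad\text{for all }j.$$
This is clear if $c_{ij}=0$. For $j=i$, the identity $[t,G_i]=q^{-2}(K_i-K_i^{-1})/(q-q^{-1})$ gives
$$[\Omega,G_i]=K_i^{-1}(b+t)\Omega-\Omega(b+t)K_i,$$
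which is the claim.

For $j\sim i$, put $b'=B_j\otimes1$ and $c=b'b-qbb'$. Expanding gives
$$\rho(\mathsf T_iB_j)-\tau_i\rho(B_j)=(1-q^2)\big(b'K_j^{-1}K_i^{-1}t+G_jK_i^{-1}(b+t)\big).$$
We have $[t,T_iF_j]=0$ and $[t,T_iG_j]=q^{-1}G_jK_i^{-1}$. Hence $[\Omega,T_iG_j]=(1-q^2)G_jK_i^{-1}(b+t)\Omega$. It remains to prove
$$(c+(1-q^2)b't)\,\Omega(t)=\Omega(q^{-1}t)\,c.$$
The defining relation of $\mathcal O$ gives $(c+(q^{-2}-1)b't)P(t)=P(q^{-1}t)(c+(1-q^2)b't)$. So both sides solve $f(q^{-2}t)=P(q^{-1}t)f(t)$ with $f(0)=c$, and they are equal.

Iterating the claim along a reduced expression in the extended affine Weyl group gives $\rho\,\mathsf T_w=\operatorname{Ad}(\Omega_w)\,\tau_w\rho$. Here $\Omega_w$ has one factor for each positive affine root $\beta$ with $w^{-1}\beta<0$. That factor is a power series, with constant term 1, in an element of affine weight $-\beta$.

For the fundamental translation $w=\omega_i$, the finite parts of these $-\beta$ are positive roots. For $w=\omega_is_i$ they are positive roots other than $\alpha_i$. By [LW, Be], the affine Chevalley generators of $\mathcal O_i$ and $U_i$ are, up to a common sign, $\mathsf T_{\omega_is_i}B_i$, $T_{\omega_is_i}E_i$ and $T_{\omega_is_i}F_i$. This proves (a) for the two generators of $\mathcal O_i$, and hence in general.

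Each $\mathsf T_{\omega_j}$ fixes $H_{i,m}$ [LW]. So a component of $\rho(H_{i,m})$ of minimal weight $\mu$ is fixed by every $\tau_{\omega_j}$. But $\tau_{\omega_j}$ shifts its loop degree by $-\langle\omega_j,\mu\rangle$, which forces $\mu=0$. All weights therefore lie in $Q^+$. By (a), the component of weight zero is the rank-one one. ∎

## 3. Straightening and the top space

The *string* of colour $i$, length $k$ and centre $u$ is the word
$$(i,u_0)(i,u_1)\cdots(i,u_{k-1}),\qquad u_s=uq^{k-1-2s}.$$
It has degree zero exactly when $u=\pm1$. We then call it *centred*. Centred strings preserve $\ell$-weights.

**Lemma 2.** Modulo shorter words, every nonempty word is a sum of words on the same multiset of letters, each of which

1. is a string, or
2. has a nonempty proper initial segment of negative degree, or
3. has a nonempty proper final segment of nonnegative degree.

*Proof.* If several components occur, use the exchange rule to collect the letters of one component. Put them first if their total degree is negative, and last otherwise. If a single nonresonant component occurs, all letters have the same degree $\pm1$, and the claim is clear.

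So suppose all letters lie in one resonant component, and write $i_r$ for $(i,\varepsilon q^r)$. We first show:

*A string $i_bi_{b-2}\cdots i_a$ followed by a letter $j_r$ with $r<b$ is a sum of words ending in a string that starts with $i_b$.*

Move $j_r$ to the left. If it reaches the front, we are done. Otherwise an arrow stops it, in one of three ways.

- **$j=i$ and $r=a-2$.** The word is already a string.

- **$j=i$ and $r\ge a$.** We reach a subword $i_{r+2}i_ri_r$, with variables $z_1,z_2,z_3$. Write its coefficient as $(q^2z_3-z_2)f$; the first factor is a unit. By (7), the operator is antisymmetric under the interchange of $z_2$ and $z_3$ in $f$. So it vanishes if $f$ is independent of $z_2,z_3$. If $f$ is divisible by $q^2z_2-z_1$, the subword can be replaced by $i_ri_{r+2}i_r$. By antisymmetry, the same holds if $f$ is divisible by $q^2z_3-z_1$. Every $f$ is a sum of these three kinds. The first $i_r$ now moves to the front.

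- **$j\sim i$.** Since $r<b$, we reach a subword $i_{r+1}i_{r-1}j_r$. Relation (4) expresses it through the other five orderings. The exchange rule reduces these to $j_ri_{r+1}i_{r-1}$ and $i_{r-1}j_ri_{r+1}$. In the first case $j_r$ moves to the front. In the second case no arrow prevents moving $i_b\cdots i_{r+1}$ to the end.

Now let $d$ and $e$ be the least and greatest degrees of the letters of the given word. Start at the last letter of degree $e$ and apply the statement repeatedly. We obtain words ending in a string whose first letter has degree $e$. If $d+e\ge0$, this string has nonnegative degree, so we are in case 1 or 3.

Reversing words and inverting all variables preserves the relations used. If $d+e<0$, the reversed argument gives case 1 or 2. ∎

**Lemma 3.** Let $\theta$ be a top $\ell$-weight of $M$. Let $\mathcal L_k\subset\operatorname{End}M_\theta$ be generated by $\mathcal H$ and the centred strings of length at most $k$.

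(a) Every word of degree zero and length $k$ preserves $M_\theta$ and acts by an element of $\mathcal L_k$. Unless it is a centred string, it acts by an element of $\mathcal L_{k-1}$.

(b) Modulo $\mathcal L_{k-1}$, a centred string of length $k$ depends only on the restriction of its coefficient to the line $z_t=cq^{k+1-2t}$, $1\le t\le k$, with parameter $c$.

(c) If $M$ is simple, its top $\ell$-weight is unique and $M_\theta$ is simple over $\bigcup_k\mathcal L_k$. The action of $\mathcal H$ and the centred strings on $M_\theta$ determines $M$.

*Proof.* Words of negative degree kill $M_\theta$. So a word of degree zero as in case 2 or 3 of Lemma 2 either kills $M_\theta$ or is a product of two shorter words of degree zero. Comparing $\ell$-weights, we may take the shorter error terms to have degree zero as well. Induction now proves (a), except for the last assertion when the word is a nontrivial permutation of a centred string.

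In that case some $(i,u_{s+1})$ precedes $(i,u_s)$. All the $(i,u_t)$ with $t>s$ can then be moved to the front, and their total degree is negative. This completes (a). Part (b) follows from (a) and the exchange rule.

For (c), two top $\ell$-weights of a simple module are connected by a word of degree zero, so they coincide by (a). Simplicity of $M_\theta$ also follows from (a). Finally, let $M'$ be simple with top $\theta$, and let $M_\theta\to M'_\theta$ be an isomorphism commuting with the stated operators. Its graph generates a submodule of $M\oplus M'$ whose $\theta$-space is that graph. This submodule is proper and projects onto both summands, so $M\cong M'$. ∎

## 4. String operators

Centred strings satisfy simple commutation relations only modulo shorter words. We obtain operators with exact relations from poles of eigenvectors in tensor products.

### 4.1. Tensoring with a Kirillov–Reshetikhin module

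Let $W=W_{i,k}(u)$ be the Kirillov–Reshetikhin module of highest weight $k\omega_i$, with highest vector $v_0$. The $U_i$-module generated by $v_0$ is an evaluation module with basis $v_s=F_i^sv_0$, $0\le s\le k$. We normalize $u$ by $x^-_{i,m}v_s=u_s^mv_{s+1}$.

By Proposition 1, the space $M\otimes\operatorname{span}(v_s)$ is stable under $\mathcal H$ and $\mathcal O_i$. On it,
$$B_i[1]\mapsto B_i[1]K_i^{-1}+F_i-K_i^{-1}E_i,\qquad B_i[z]\mapsto B_i[z]K_i+quK_iF_i-(qu)^{-1}E_i.\tag{8}$$
The action of $\Theta$ is triangular, with diagonal block $\gamma_s\Theta$ on $M\otimes v_s$. Here $\gamma_{s+1}=\gamma_sA_{(i,u_s)}$. The $i$-th component of $\gamma_0$ is
$$\psi_{k,u}(z)\psi_{k,u}(z^{-1})=\prod_{s=0}^{k-1}Y_{u_s}(z),\qquad\text{where }\ \psi_{k,u}(z)=\frac{q^kz-q^{-1}u}{z-q^{k-1}u},$$
and its other components are 1.

Now let $u$ be an indeterminate, and extend scalars as needed. Distinct diagonal blocks then have disjoint spectra. Spectral projection gives maps $\iota_s:M\to M\otimes W$ with
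$$\iota_sm\in m\otimes v_s+\sum_{t<s}M\otimes v_t,\qquad \Theta\,\iota_s=\iota_s\,\gamma_s\Theta.$$
Write $\iota_km=\sum_sJ_sm\otimes v_s$, and put $J(u)=J^M_{i,k}(u)=J_0$.

Let $h=H_{i,1}=q^2B_i[z]B_i[1]-B_i[1]B_i[z]$. Computing its action from (8), we find that $J_k=1$, $J_{k+1}=0$, and for $s<k$,
$$(\operatorname{ad}h-\Lambda_s)J_s=(q^2-q^{-2})[s+1][k-s]\,B_i[z+u_s^{-1}]\,J_{s+1}+\mu_su^{-1}J_{s+2}.\tag{9}$$
Here the $\mu_s$ are constants, and
$$\Lambda_s=\sum_{t=s}^{k-1}\eta(u_t)=[2][k-s](q^su^{-1}-q^{-s}u).$$
This recursion determines $J$. The same computation gives
$$\iota_1m=m\otimes v_1+(q^k-q^{-k})B_i[z/(u_0-z)]m\otimes v_0.$$
We also have
$$B_{(i,u_s)}[f]\,\iota_s=f(u_s)\,\iota_{s+1},\qquad B_i[f](m\otimes v_0)=B_i[f\psi_{k,u}]m\otimes v_0+f(u_0)\,\iota_1m.\tag{10}$$
Indeed, for $f=1$ and $f=z$ these follow from (8), and commuting with $h$ extends them to all $f$. For $j\ne i$, Proposition 1(a) gives $B_j[f](m\otimes v_0)=B_j[f]m\otimes v_0$.

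Take a second module $W'=W_{j,l}(w)$, with $w$ an independent indeterminate, and mark its data with primes. Let $\sigma$ and $\sigma'$ be the strings of $W$ and $W'$, with coefficient 1. If $i=j$, put
$$\pi=\prod_s\psi_{l,w}(u_s),\qquad\pi'=\prod_t\psi_{k,u}(w_t).$$
If $i\ne j$, put $\pi=\pi'=1$. Let $\langle\,\cdot\,\rangle\in M$ denote the coefficient of the highest vector of the auxiliary tensor factors.

By (10),
$$\sigma(m\otimes v_0\otimes v_0')=\pi\,\iota_km\otimes v_0',\qquad\sigma(m\otimes v_0'\otimes v_0)=\iota_k(m\otimes v_0').$$
The normalized $R$-matrix is a $U$-isomorphism $W\otimes W'\cong W'\otimes W$ matching the highest vectors (see [FR]). Therefore
$$\big\langle J_{i,k}^{M\otimes W'}(u)(m\otimes v_0')\big\rangle=\pi\,J^M_{i,k}(u)m.\tag{11}$$
By (9), $J^{M\otimes W'}_{i,k}(u)$ is regular at every fixed $w\in\mathbb C^\times$ while $u$ remains generic. So (11) can be specialized in $w$.

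### 4.2. The operators $X_p$

Fix a top $\ell$-weight $\theta$ of $M$ and an index $p=(i,\varepsilon,k)$. Use the formal coordinate $u=\varepsilon e^x$.

At $x=0$, the proper nonempty initial segments of the string have positive degree. So the only $\ell$-weight of $M\otimes\operatorname{span}(v_s)$ that meets $\theta\gamma_k$ there is $\theta\gamma_0$. The projection onto the sum of these two $\ell$-weight spaces is therefore regular at $x=0$. Applying it to $m\otimes v_k$ gives
$$\iota_km=X_p(x)m\otimes v_0+(\text{regular at }x=0)\qquad(m\in M_\theta),\tag{12}$$
where $X_p(x)\in x^{-1}\operatorname{End}(M_\theta)[x^{-1}]$ is the polar part of $J(u)|_{M_\theta}$. Put
$$X_p[f]=\operatorname*{Res}_{x=0}f(x)X_p(x)\,dx\qquad(f\in\mathbb C[[x]]).$$

Let $H\in\mathfrak h$, and write $[H,B_i(z)]=\varphi_i(z)B_i(z)$. The intertwining property of $\iota_k$ gives
$$[H,X_p[f]]=X_p[\lambda_pf],\qquad\lambda_p(x)=\sum_s\varphi_i(u_s).\tag{13}$$
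The series $\lambda_p$ is odd.

**Lemma 4.** The algebra $\mathcal L_N$ is generated by $\mathcal H$ and the $X_{i,\varepsilon,k}[f]$ with $k\le N$.

*Proof.* By (9), $J$ is a sum of words of length at most $k$. Up to a nonzero constant, the words of length $k$ have coefficient
$$\prod_{t=1}^k\frac{z_t+u_{k-t}^{-1}}{\sum_{r=1}^t(\eta(z_r)-\eta(u_{k-r}))}.$$
On the line $z_t=cq^{k+1-2t}$, this is a nonzero constant times
$$c^k\prod_{s=0}^{k-1}(cq^s-uq^{-s})^{-1}.$$
Near $(c,u)=(-\varepsilon,\varepsilon)$ this function is regular. Near $(\varepsilon,\varepsilon)$ it is a unit divided by $c-u$. By Lemma 3, $X_p[f]$ is therefore congruent modulo $\mathcal L_{k-1}$ to the string centred at $\varepsilon$, with coefficient $f$ times a unit. Induct on $k$. ∎

### 4.3. Commutation relations

Let $p'=(j,\varepsilon',l)$ and $w=\varepsilon'e^y$. Put $\xi=w/u$ and
$$r_{pp'}(y-x)=\prod_{s,t}\zeta_{ij}(u_s,w_t)=\prod_e\frac{\xi q^e-q^{c_{ij}}}{\xi q^{c_{ij}}-q^e}.$$
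Here $e$ runs over the multiset of the $kl$ numbers $(l-1-2t)-(k-1-2s)$. The second equality uses the symmetry of this multiset under $e\mapsto-e$.

Thus $r_{pp'}=r_{p'p}$ is a unit power series, and $r_{pp'}(x)r_{pp'}(-x)=1$. The product equals $1$ at $\xi=-1$ and $(-1)^{\#\{e\ne c_{ij}\}}$ at $\xi=1$. Counting gives
$$s_{pp'}:=r_{pp'}(0)=\begin{cases}-1&\text{if }p=p',\\-1&\text{if }i\sim j,\ \varepsilon=\varepsilon'\text{ and }\min(k,l)\text{ is odd},\\ \phantom{-}1&\text{otherwise.}\end{cases}$$

**Proposition 5.** There is a scalar rational function $g_k(u)$, independent of $M$, with the following properties. Put $\Psi_p(x)=g_k(u)\prod_s\Theta_i(u_s)$. For all $f\in\mathbb C[[x,y]]$,
$$\operatorname*{Res}_{x,y}f\cdot\big(X_{p'}(y)X_p(x)-r_{pp'}(y-x)X_p(x)X_{p'}(y)\big)=\delta_{pp'}\operatorname*{Res}_xf(x,-x)\Psi_p(x).\tag{14}$$
The eigenvalue $g_k(u)\prod_s\theta_i(u_s)$ of $\Psi_p$ has order $-(2n_p+1)$ at $x=0$.

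*Proof.* For $m\in M_\theta$, consider the rational function
$$G(u,w)m=\pi'^{-1}\langle\iota'_l\iota_km\rangle=(\pi\pi')^{-1}\langle\sigma'\sigma(m\otimes v_0\otimes v_0')\rangle.$$
We determine its poles through the point $x=y=0$ and then compare its two iterated residues.

*Location of the poles.* The factor $\pi'^{-1}$ depends only on $w/u$. It is regular at our point, because a centred string containing the zero $\varepsilon q^{-k-1}$ of $\psi_{k,\varepsilon}$ also contains its pole $\varepsilon q^{k-1}$.

The vector $\iota'_l\iota_km$ is a spectral projection of $m\otimes v_k\otimes v'_l$ inside the $\mathcal H$-stable space $M\otimes\operatorname{span}(v_s)\otimes\operatorname{span}(v'_t)$. Its poles lie on curves where $\theta\gamma_k\gamma'_l$ equals another $\ell$-weight $\theta'\gamma_s\gamma'_t$. Since $\theta$ is top, such a curve through our point requires $s\in\{0,k\}$, $t\in\{0,l\}$ and $\theta'=\theta$.

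The cases $(s,t)=(0,l)$ and $(k,0)$ give the curves $x=0$ and $y=0$. In the case $(0,0)$, the combined multiset of letters of the two strings must be invariant under inversion along the curve. This forces $p=p'$ and $x+y=0$.

*The poles on the axes.* By (12), and by (11) with the two modules interchanged,
$$G\equiv J'(w)X_p(x)\quad\text{modulo functions regular along }x=0.$$
By (7) and (10), $\sigma'\sigma=r_{pp'}\sigma\sigma'$ on $M\otimes v_0\otimes v_0'$. Interchanging the tensor factors therefore gives
$$G\equiv r_{pp'}J(u)X_{p'}(y)\quad\text{modulo functions regular along }y=0.$$

*The pole on $x+y=0$, for $p=p'$.* Along $uw=1$, the letter $(i,w_t)$ meets $(i,u_{k-1-t}^{-1})$ and no other letter that acts nontrivially. By the Chinese remainder theorem, the sum of their operators, with coefficient 1, is regular along this curve.

Apply these sums, for $t=0,\dots,k-1$ in turn, to $\iota_km\otimes v'_0$. All mixed terms vanish, as their $\ell$-weights do not occur. Hence $(\sigma'+\sigma^*)(\iota_km\otimes v_0')$ is regular along the curve, where $\sigma^*$ is the string with centre $u^{-1}$.

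We compute $\sigma^*\sigma(m\otimes v_0\otimes v'_0)$ from the middle outwards, using (7). On the block indexed by $v_s\otimes v'_0$, the letter $(i,u_s^{-1})$ acts as zero. So the word $(i,u_s)(i,u_s^{-1})$ acts there as a scalar function of $u$ times the residue of $\Phi_i$ at $u_s$. This pole is simple and comes from $\gamma_s$. It follows that
$$\langle\sigma^*\sigma(m\otimes v_0\otimes v_0')\rangle=g(u)\prod_s\psi_{k,w}(u_s)\,\psi_{k,w}(u_s^{-1})\,\Theta_i(u_s)\,m,$$
with $g$ scalar and independent of $M$. The product $\prod_s\psi_{k,w}(u_s^{-1})$ has a simple pole along $uw=1$. So the polar part of $G$ there is $\Psi_p(x)/(x+y)$, with $\Psi_p$ of the stated form.

*Comparison of residues.* The function $G-\delta_{pp'}\Psi_p(x)/(x+y)$ has poles only on the axes. So after multiplication by $f$, its two iterated residues agree. This is (14).

*The order of $g_k$.* For $p=p'$ the argument involves only $\mathcal O_i$, so it applies to the character (5). Choose $b_\pm$ algebraically independent over $\mathbb Q(q)$. Then $\vartheta_i$ has no zero or pole in $\pm q^{\mathbb Z}$.

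In (9) we now have $\operatorname{ad}h=0$. Among the $\Lambda_s$ with $s<k$, only $\Lambda_0$ vanishes at $u=\varepsilon$, and it vanishes simply. The residue of $J$ is a polynomial in $b_\pm$ whose top-degree term is a nonzero multiple of $\prod_sB_i[z+u_s^{-1}]$. So $J$ has exactly a simple pole. By (14), so does $\Psi_p$. This fixes the order of $g_k$ at $\varepsilon$ and gives the stated order for every $\theta$. ∎

## 5. The Clifford structure

Let $M$ be simple, with top $\ell$-weight $\theta$. All sufficiently large $N$ satisfy
$$\text{every letter of degree at least }N\text{ kills }M_\theta.\tag{$*_N$}$$
Fix such an $N$, and consider only the indices $p=(i,\varepsilon,k)$ with $k\le N$. Centred strings of length greater than $N$ kill $M_\theta$. By Lemmas 3 and 4, $M_\theta$ is simple over $\mathcal H$ and these $X_p$. Define
$$V_N(M)=\{v\in M_\theta:\ \Theta v=\theta v,\ \ X_p[x^a]v=0\text{ for all such }p\text{ and all }a\ge0\text{ with }a>n_p\}.$$
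The numbers $n_p$ are integers because $\theta_i(1/z)=\theta_i(z)$. So $D(\theta)$ and $C_N$ are defined before we know that $\theta$ is dominant.

**Proposition 6.** For $p\in D(\theta)$, the operator $X_p[x^{n_p}]$ preserves $V_N(M)$. Its square there is a nonzero scalar depending only on $\theta$ and $p$. Dividing by fixed square roots of these scalars makes $V_N(M)$ a simple $C_N$-module. Moreover,
$$\dim M_\theta=2^{\sum_{p\in D(\theta),\,k\le N}n_p}\dim V_N(M).\tag{15}$$
Two simple modules with top $\theta$ that satisfy $(*_N)$ are isomorphic if their $C_N$-modules are isomorphic.

*Proof.* **Step 1: replacing $r_{pp'}$ by its constant term.** In (13), the $\varphi_i$ can be arbitrary Laurent polynomials with $\varphi_i(1/z)=-\varphi_i(z)$. Choose their jets at $\varepsilon q^{k-1}$ successively for $k=1,\dots,N$. In this way we can prescribe arbitrary finite jets of all the odd series $\lambda_p$.

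Write $r_{pp'}=s_{pp'}e^{L_{pp'}}$ with $L_{pp'}$ odd, and put
$$a_{pp'}(x,y)=\tfrac12\big(L_{pp'}(y-x)+L_{pp'}(y+x)\big).$$
This series is even in $x$ and odd in $y$. It satisfies $a_{pp'}(x,y)-a_{pp'}(y,x)=L_{pp'}(y-x)$.

Only finite jets affect the polar parts under consideration. So we can choose $H_{p,d}\in\mathfrak h$ such that $\Gamma_p(x)=\exp\sum_dx^{2d}(H_{p,d}-\theta(H_{p,d}))$ satisfies
$$\Gamma_p(x)X_{p'}(y)=e^{a_{pp'}(x,y)}X_{p'}(y)\Gamma_p(x)$$
on polar parts in $y$. Here $\theta(H)$ is the eigenvalue of $H$ on $M_\theta$.

Put $\tilde X_p[f]=\operatorname{Res}_xf(x)X_p(x)\Gamma_p(x)$. Then (14) becomes
$$\tilde X_{p'}[g]\tilde X_p[f]-s_{pp'}\tilde X_p[f]\tilde X_{p'}[g]=\delta_{pp'}(f,g)_p,$$
where
$$(f,g)_p=\operatorname*{Res}_xf(x)g(-x)e^{a_{pp}(-x,x)}\Psi_p(x)\Gamma_p(x)^2.$$
By (6) and (13), moving $\Psi_p(x)$ past $X_{p'}(y)$ produces the factor $r_{pp'}(y-x)^{-1}r_{pp'}(y+x)^{-1}$. Moving $\Gamma_p(x)^2$ produces its inverse. So $(f,g)_p$ commutes with all the generators and is a scalar. It is computed by replacing $\Theta$ with $\theta$ and $\Gamma_p$ with 1.

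**Step 2: the radical.** By Proposition 5, the radical of $(\ ,\ )_p$ is $x^{2n_p+1}\mathbb C[[x]]$ if $n_p\ge0$, and is everything otherwise. The $\tilde X_p[f]$ with $f$ in the radical have square zero and commute up to sign with all $\tilde X_{p'}[g]$. Their span is finite-dimensional and stable under $\operatorname{ad}\mathfrak h$. They therefore generate a nilpotent ideal and act as zero.

So $M_\theta$ is a module over the algebra $\mathcal C$ defined as the tensor product, twisted by the signs $s_{pp'}$, of the Clifford algebras of the nondegenerate quadratic spaces
$$R_p=\mathbb C[[x]]/(x^{2n_p+1}),\qquad p\in D(\theta),\ k\le N.$$

**Step 3: the action of $\mathcal H$.** For $H\in\mathfrak h$, multiplication by the odd series $\lambda_p$ is a skew operator on $R_p$. So $\operatorname{ad}H$ agrees on $\mathcal C$ with $\operatorname{ad}Q_H$, for a quadratic element $Q_H\in\bigoplus_p\mathfrak{so}(R_p)\subset\mathcal C$.

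The $Q_H$ commute with each other, so $H-Q_H$ commutes with $\mathcal C$ and with $\mathfrak h$. It is therefore scalar. As $Q_H$ is a sum of commutators, taking traces gives $H=\theta(H)+Q_H$. Thus $M_\theta$ is a simple $\mathcal C$-module, and this structure determines the action of $\mathcal H$ and of the $X_p$.

**Step 4: reduction to $C_N$.** The subspace $x^{n_p+1}R_p$ is maximal isotropic, with orthogonal complement $x^{n_p}R_p$. Split $R_p$ into a line and a hyperbolic space containing this subspace. The hyperbolic parts generate a full matrix algebra of size $2^{\sum n_p}$. So taking the common kernel of the $x^{n_p+1}R_p$ is a Morita equivalence from $\mathcal C$ to $C_N$. The generators of $C_N$ act by the normalized $\tilde X_p[x^{n_p}]$.

Multiplication by $\lambda_p$ strictly raises the order in $x$. So $Q_H$ is a sum of products of two orthogonal vectors of some $R_p$, one of which lies in $x^{n_p+1}R_p$. Hence $Q_H$ kills the common kernel. There $\Theta=\theta$ and $\tilde X_p=X_p$, so the common kernel is exactly $V_N(M)$.

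This proves the assertions about $M$. To compare two modules, use the same $H_{p,d}$ for both. An isomorphism of $C_N$-modules then gives an isomorphism of top spaces commuting with $\mathcal H$ and the $X_p$. By Lemma 4, applied to the direct sum, and by $(*_N)$, it commutes with all centred strings. Now use Lemma 3(c). ∎

By (15), only finitely many $n_p$ are positive. Once $N$ exceeds all their lengths $k$ and $(*_N)$ holds, the decreasing spaces $V_N(M)$ are constant. Call this space $V(M)$. It is a finite-dimensional simple $C(\theta)$-module, and **the pair $(\theta,V(M))$ determines $M$**.

## 6. Top $\ell$-weights are dominant

Keep $M$ and $\theta$ as in §5.

**Lemma 7.** If $(i,a)\in\Sigma$, then $\sum_{s\ge0}\operatorname{ord}_{q^{-2s}a}\vartheta_i\ge0$.

*Proof.* Put $a_s=q^{-2s}a$ and $o_s=\operatorname{ord}_{a_s}\vartheta_i$. It suffices to show, for every such $a$, that some sum $o_0+\dots+o_t$ is nonnegative, since we can then concatenate such blocks. Suppose that all these sums are negative.

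Let $v\in M_\theta$ be an eigenvector of $\mathcal H$. Apply the word $(i,a_0)\cdots(i,a_{k-1})$ with a coefficient $f$, followed by $(i,a_{k-1}^{-1})\cdots(i,a_0^{-1})$. Each inverse letter kills $v$. So (7) contracts the pairs from the middle outwards.

Write $z_s=a_s(1+x_s)$. By (6), the contraction at $a_s$ is the residue in $x_s$ against a unit times $x_s^{o_s}/(x_s-x_{s-1})$. The denominator is absent for $s=0$. Absorbing the units into $f$, we obtain $v$ times
$$\operatorname*{Res}_{x_0}\cdots\operatorname*{Res}_{x_{k-1}}\ f\,\prod_{s\ge0}x_s^{o_s}\prod_{s\ge1}(x_s-x_{s-1})^{-1},$$
where $(x_s-x_{s-1})^{-1}$ is expanded in powers of $x_{s-1}/x_s$.

Take $f=x_{k-1}^d$ with $d=-1-(o_0+\dots+o_{k-1})\ge0$. For $e\ge0$, the residue of $x_s^e/(x_s-x_{s-1})$ is $x_{s-1}^e$. By our assumption, every intermediate exponent is nonnegative, and the last one is $-1$. So the iterated residue is 1.

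Hence $\theta A_{(i,a_0)}\cdots A_{(i,a_{k-1})}$ is an $\ell$-weight for every $k$. This contradicts $\dim M<\infty$. ∎

**Proposition 8.** The tuple $\theta$ is dominant.

*Proof.* For a coset $C\in\mathbb C^\times/q^{2\mathbb Z}$, put $e_i(C)=\sum_{a\in C}\operatorname{ord}_a\vartheta_i$. Since $\theta_i(0)=\theta_i(\infty)=1$,
$$\sum_Ce_i(C)=4.\tag{16}$$
For nonresonant $C$, Lemma 7 and inversion symmetry give $e_i(C)\ge0$.

There are four resonant cosets, represented by $\pm1$ and $\pm q$. If $\varepsilon q^{k+1}\in C$ and $k$ is large, then $e_i(C)=-2n_{i,\varepsilon,k}$. So for resonant $C$, the number $e_i(C)$ is even and nonnegative.

Suppose that $e_i(C)=e_j(qC)=0$ for some $i\sim j$ and some resonant $C$. For all large $k$ of one parity, $V(M)$ then carries the involutions $d_k=c_{i,\varepsilon,k}c_{i,\varepsilon,k+2}$ and $c_{j,\varepsilon,k+1}$. The element $d_k$ anticommutes with $c_{j,\varepsilon,k'+1}$ if $k'=k$, and commutes with it otherwise. So the $c_{j,\varepsilon,k+1}$ lie in distinct joint eigenspaces for conjugation by the $d_k$. They are linearly independent, which is impossible in $\operatorname{End}V(M)$.

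Hence $e_i(C)+e_j(qC)\ge2$ for each of the four resonant cosets. Every node has a neighbour. Summing and using (16), we find that equality holds throughout, and that $e_i$ vanishes on nonresonant cosets.

Let $Z_i\subset\{\pm1,\pm q\}$ represent the two cosets with $e_i(C)=2$. For $j\sim i$, the set $Z_j$ represents the two resonant cosets not meeting $qZ_i$. This gives exactly the six types.

After removing the factor attached to $Z_i$, the divisor of $\vartheta_i$ is invariant under inversion, even at $\pm1$, and of degree zero on each coset. The function $Y_a$ has zeros $(q^{-2}a)^{\pm1}$ and poles $a^{\pm1}$. So the divisor is a unique integer combination of the divisors of the $Y_a$ with $(i,a)\in\Sigma$ and the $Y_{\varepsilon q^{k+1}}$ with $k\ge1$. For $(i,a)\in\Sigma$, the coefficient is $\sum_{s\ge1}\operatorname{ord}_{q^{-2s}a}\vartheta_i$, which is nonnegative by Lemma 7. ∎

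## 7. Construction of all simple modules

### 7.1. Seeds

Given a type, define scalars $\beta_{i,\pm}$ by the following table.

| $Z_i$ | $\beta_{i,+}$ | $\beta_{i,-}$ |
|---|---|---|
| $\{1,-1\}$ | $0$ | $0$ |
| $\{q,-1\}$ | $-(q+1)^{-2}$ | $0$ |
| $\{1,-q\}$ | $0$ | $-(q+1)^{-2}$ |
| $\{q,-q\}$ | $-1/(4q)$ | $-1/(4q)$ |
| $\{-1,-q\}$ | $(q-1)^{-2}$ | $0$ |
| $\{1,q\}$ | $0$ | $(q-1)^{-2}$ |

Take generators $b_{i,\varepsilon}$ with $b_{i,\varepsilon}^2=\beta_{i,\varepsilon}$, and set $b_{i,\varepsilon}=0$ when $\beta_{i,\varepsilon}=0$. Let $b_{i,\varepsilon}$ and $b_{j,\varepsilon}$ anticommute for $i\sim j$, and let all other pairs commute. A *seed* is a simple module $S$ of this twisted group algebra. Seeds are affine analogues of the spin and one-dimensional representations of $U'_q(\mathfrak{so}_n)$ in [IK].

Formula (5), with $b_\varepsilon=b_{i,\varepsilon}$, makes $S$ an $\mathcal O$-module. Relations (1) and (2) follow from the commutation rules. Relation (3) reduces to
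$$(q+1)^2\beta_{i,\varepsilon}-(q-1)^2\beta_{i,-\varepsilon}=-1\quad\text{whenever }j\sim i\text{ and }\beta_{j,\varepsilon}\ne0,$$
which the table satisfies. By (5), $\Theta_i$ acts on $S$ by the scalar $(1-z^2)^{-2}\prod_{c\in Z_i}(1-cz)(1-z/c)$.

### 7.2. Every dominant tuple occurs

**Lemma 9.** Let $\theta$ be top in $M$. Let $W=W_{i,k}(u)$, where $u\in\mathbb C^\times$ and the string of $W$ has nonnegative degree. Then $\theta\gamma_0$ is top in $M\otimes W$. If the string has positive degree, the corresponding $\ell$-weight space is $M_\theta\otimes v_0$.

*Proof.* The currents $\sum_mx^-_{j,m}z^{-m}$ satisfy (2) and (4) with zero right-hand sides. So Lemma 2 holds for them without shorter terms. Their letters multiply the eigenvalues of $\phi^+(z)\phi^-(z^{-1})$ by the same tuples $A_{\mathsf a}$, and they generate $W$ from $v_0$.

Consider a shortest word of negative degree that does not kill $v_0$. In cases 2 and 3 of Lemma 2, a proper initial segment would have negative degree. So the word may be taken to be a string. But a string that does not kill $v_0$ is an initial segment of the string of $W$, and has nonnegative degree. Hence every word of negative degree kills $v_0$.

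If the string of $W$ has positive degree, the same argument shows that all nonempty words of degree at most zero kill $v_0$. Both claims now follow from Proposition 1(b). ∎

Tensoring with $W_{i,1}(a)$, where $\deg(i,a)>0$, multiplies $\theta_i$ by $Y_a$. Since $Y_aY_{q^2/a}=1$ and $Y_{\pm q}=1$, tensoring with $W_{i,k}(\varepsilon)$ multiplies $\theta_i$ by $Y_{\varepsilon q^{k+1}}^{-1}$. Starting from a seed, we thus obtain any dominant $\theta$ as a top $\ell$-weight.

Fix a dominant $\theta$, and let $M_0$ be a composition factor of this tensor product containing $\theta$. For large $k$, the central elements $c_{i,\varepsilon,k}c_{i,\varepsilon,k+2}$ act on $V(M_0)$ by signs. **Choose the square roots in Proposition 6 so that $V(M_0)$ is stable.** It remains to show that the modules $V(M)$ are exactly the stable simple $C(\theta)$-modules.

### 7.3. Changing signs

Let $M$ be simple with top $\theta$. We describe two operations that preserve $\theta$ and change the signs of the $c_p$.

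**Operation I.** Tensor with $W_{j,l}(\varepsilon q)$. Its string has positive degree. Its function
$$\psi(z)=\frac{q^lz-\varepsilon}{z-\varepsilon q^l}$$
satisfies $\psi(z)\psi(1/z)=1$. By Lemma 9, $\theta$ is top in the tensor product, with $\ell$-weight space $M_\theta\otimes v_0$.

By (11), $X_p[f]$ acts on this space as $X_p[\pi f]$. Here $\pi=1$ unless $p$ has colour $j$. In that case
$$\pi=\prod_{e=k-1,k-3,\dots,1-k}\frac{\varepsilon uq^l-q^e}{\varepsilon uq^e-q^l}.$$
This equals $1$ at $u=-\varepsilon$ and $(-1)^{\min(k,l)}$ at $u=\varepsilon$. In particular it is a unit, so the top space is still simple.

Pass to the unique composition factor containing $\theta$. The effect on $V(M)$ is
$$c_{j,\varepsilon,k}\mapsto(-1)^{\min(k,l)}c_{j,\varepsilon,k},$$
with all other generators unchanged.

If $l<N$, this operation preserves $(*_N)$. To see this, take $f$ divisible by $z-u_0$ in (10) and specialize. Every letter other than $(j,\varepsilon q^l)$ then acts on $M\otimes v_0$ through the same letter on $M$.

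**Operation II.** Twist by the automorphism $B_j(z)\mapsto-B_j(z)$ that fixes the other currents. By (9), this multiplies $c_{j,\pm1,k}$ by $(-1)^k$. It also preserves $(*_N)$.

Let $N$ be large relative to $\theta$. The functions $(-1)^{\min(k,l)}$ with $l<N$ generate all sign functions on $\{1,\dots,N\}$ that agree at $N-1$ and $N$. By the list of types, for each $j$ there is at most one $\varepsilon$ for which both $(j,\varepsilon,N-1)$ and $(j,\varepsilon,N)$ lie in $D(\theta)$. Operation II separates these two indices.

So Operation I with $l<N$, together with Operation II, realizes every sign change of the generators of $C_N$. Both operations preserve the equalities $c_{i,\varepsilon,k+2}=c_{i,\varepsilon,k}$ for $k\ge N-1$. Sign changes act transitively on simple $C_N$-modules, so we have proved the following.

**Lemma 10.** For all sufficiently large $N$, every simple $C_N$-module is the restriction of $V(M_1)$ for some simple $M_1$ obtained from $M_0$ by these operations. This $M_1$ satisfies $(*_N)$, and $c_{i,\varepsilon,k+2}=c_{i,\varepsilon,k}$ on $V(M_1)$ for $k\ge N-1$. ∎

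### 7.4. Proof of the Theorem and the Corollary

By §§5–6, the map $M\mapsto(\theta,V(M))$ is injective and $\theta$ is dominant.

Let $M$ be simple with top $\theta$, and take $N$ large for $M$ as well as for $M_0$. Lemma 10 gives $M_1$ with $V(M_1)\cong V(M)$ over $C_N$. Both modules satisfy $(*_N)$, so $M\cong M_1$ by Proposition 6. In particular $V(M)$ is stable.

Conversely, let $V$ be a stable simple $C(\theta)$-module. Take $N$ so large that its stability relations hold for $k\ge N-1$. Then $V$ is simple over $C_N$. Lemma 10 gives $M_1$ with $V(M_1)\cong V$ over $C_N$, and hence over $C(\theta)$. The dimension formula is (15). This proves the Theorem.

For the Corollary, $M_0$ occurs in a tensor product of the stated form, and Operation I adds one more factor. Operation II is the automorphism $B_i\mapsto(-1)^{\langle\omega_j,\alpha_i\rangle}B_i$. It is compatible under $\rho$ with conjugation by a torus element on $U$, which preserves the isomorphism class of each Kirillov–Reshetikhin module. So it only changes the seed within its type.

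Finally, the eigenvalues of $\phi_i^+(z)\phi_i^-(z^{-1})$ on a type 1 module $W$ are monomials in the $Y_a^{\pm1}$ [FR]. These do not change the numbers $e_i(C)$. So every composition factor of $S\otimes W$ has the type of $S$. The seed with all $Z_i=\{1,-1\}$ is the trivial module, and tensoring it with $W$ gives the restriction of $W$. ∎
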